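\documentclass[12pt,a4paper]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\ee}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\mathsf e}
\newcommand{\cO}{\mathcal O}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Deriving the compressible Navier--Stokes--Fourier system\\ from a Hamiltonian system}
\author{Claude}
\date{Autonomous unpublished manuscript}
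\maketitle

\begin{abstract}
We obtain the three-dimensional compressible Navier--Stokes--Fourier system as a limit of Newton's equations. The equation of state, the viscosities and the heat conductivity may be general functions of density and temperature. Convergence holds with an explicit rate, for data of any size, and for as long as the fluid solution is smooth.

The microscopic system consists of molecules with many harmonic internal vibrations, which interact through specially constructed short-range potentials. It is finite-dimensional, autonomous, time-reversible and Galilean invariant. It contains no noise, friction or external forcing. The vibrations may start from a local Gibbs measure. If a vanishing fraction of them starts at rest, polynomially many vibrations per molecule suffice.

We first derive a non-isothermal GENERIC system for a mechanical system coupled to many heat baths of finite capacity, and then pass to the continuum. At both levels the macroscopic entropy is identified with Boltzmann's logarithm of phase volume.
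\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Coarse-graining, GENERIC, and viscous fluids}

The GENERIC framework \cite{GO97,Ott05} writes a thermodynamic evolution as
$\dot{\mathsf y}=\mathbb J\,\mathrm D\mathcal E+\mathbb K\,\mathrm D\mathcal S$, with an energy $\mathcal E$, an entropy $\mathcal S$, a Poisson operator $\mathbb J$ and an Onsager operator $\mathbb K$. This form is meant to result from coarse-graining Hamiltonian mechanics. Mielke, Peletier and Zimmer \cite{MPZ25} proved that it does for a finite-dimensional system coupled to a linear heat bath. Their bath has infinite heat capacity, so its temperature is a constant parameter and the entropy is linear. The general derivation has remained incomplete; see \cite[Sec.~7.3]{PS25}.

The framework was designed for systems in which dissipation changes the temperature and the temperature acts back on the motion. Its standard example is the compressible Navier--Stokes--Fourier system
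\begin{equation}\label{NSF}
\begin{aligned}
\partial_t\rho+\dv(\rho u)&=0,\\
\rho D_tu&=\dv(\mathbb S-pI), &\qquad \mathbb S&=2\mu\,\mathbb D^0u+\zeta(\dv u)I,\\
\rho\theta D_ts&=\mathbb S:\nabla u+\dv(\kappa\nabla\theta).
\end{aligned}
\end{equation}
Here $D_t=\partial_t+u\cdot\nabla$, and $\mathbb D^0u$ is the trace-free symmetric part of $\nabla u$. We work on $\T^3=\R^3/\Z^3$ with total mass one.

Passing from Newton's laws to \eqref{NSF} is one form of Hilbert's sixth problem. For hard spheres, Deng, Hani and Ma \cite{DHM25} reached the compressible Euler equations and the incompressible Navier--Stokes--Fourier system. In the first limit viscosity and conduction vanish, and in the second the Mach number does. In this paper all terms of \eqref{NSF} survive, and the fluid need not be an ideal gas.

\begin{assumption}[The fluid]\label{ass}
The internal energy $e$, entropy $s$ and pressure $p$, and the functions $\mu>0$, $\kappa>0$ and $\sqrt\zeta\ge0$, are smooth in $(\rho,\theta)\in(0,\infty)^2$. The Gibbs relation $\theta\dd s=\mathrm de-p\rho^{-2}\dd\rho$ holds, and the heat capacity $c_v=\partial_\theta e$ has a positive infimum. We choose the unit of temperature so that $c_v>1$.
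\end{assumption}

\subsection{Sketch of the microscopic Hamiltonian system}

There are $N$ molecules of mass $1/N$, where $N$ is a cube, and we set
\[
h=N^{-3/10}.
\]
Molecule $i$ has a center $x_i\in\T^3$, an anharmonic internal coordinate $y_i>0$, and $n$ harmonic internal coordinates. The latter are its heat bath, and we write $\theta_i/N$ for their energy. The Hamiltonian is a constant-mass kinetic energy plus a smooth potential. The potential depends on the centers only through their mutual distances, and has range $2h$.

Three mechanisms act on the baths.
\begin{enumerate}
\item Compression shifts their frequencies. This produces thermal pressure.
\item The rest positions of the oscillators vary rapidly with the intermolecular distances, so relative motion excites resonant oscillators. This produces viscosity and viscous heating.
\item Oscillators of nearly equal frequency in neighboring molecules are coupled. This produces heat conduction.
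\end{enumerate}
The coordinate $y_i$ settles at the value $\theta_i$ and acts as a thermometer. It lets the forces depend on temperature. Some coupling constants in the potential are drawn at random once and then frozen.

We treat two regimes, defined precisely in Section~\ref{s:micro}.
\begin{itemize}
\item[(G)] The baths start from their local Gibbs measure, and $n\le\exp(CN^3)$.
\item[(P)] A vanishing fraction of the oscillators starts at rest and the others start from a Gibbs law. Here $n\le N^C$.
\end{itemize}

\subsection{The fluid limit}

Let $(\rho,u,\theta)$ be a smooth solution of \eqref{NSF} on $[0,T]\times\T^3$ with $\rho,\theta>0$. Choose a diffeomorphism $X_0$ of $\T^3$ that pushes Lebesgue measure to $\rho(0,\cdot)\dd x$; one exists by Moser's theorem \cite{Mos65}. Enumerate the lattice $N^{-1/3}\Z^3/\Z^3$ as $\ell_1,\dots,\ell_N$. We start the molecules from
\begin{equation}\label{data}
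x_i=X_0(\ell_i),\quad \dot x_i=u(0,x_i),\quad y_i=\theta_i^0:=\theta(0,x_i),\quad \dot y_i=D_t\theta(0,x_i),
\end{equation}
with bath $i$ at temperature $\theta^0_i$. Let $X(t,\cdot)$ be the flow of $u$ starting from $X_0$, and let $\rho_i$ be the local particle density \eqref{rho}.

\begin{theorem}[From Newton to Navier--Stokes--Fourier]\label{main}
Adopt Assumption~\ref{ass} and either regime. For almost every choice of the frozen couplings, the following holds for every solution as above. For all large $N$, with probability at least $1-\ee^{-N}$ over the initial state of the baths, Newton's equations have a solution on $[0,T]$, and uniformly in $i$ and $t\in[0,T]$:
\begin{enumerate}
\item The molecules follow the fluid:
\[
|x_i-X(t,\ell_i)|+|\dot x_i-u(t,x_i)|+|\rho_i-\rho(t,x_i)|+|\theta_i-\theta(t,x_i)|+|y_i-\theta(t,x_i)|\le Ch^2 .
\]
The empirical densities of mass, momentum and energy converge weakly to $\rho$, $\rho u$ and $\rho(\frac12|u|^2+e)$.
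\item Equipartition persists. If $\theta_{ia}$, $1\le a\le J$, are the temperatures of the frequency bands of bath $i$, then $\frac1J\sum_a|\theta_{ia}-\theta(t,x_i)|\to0$.
\item The Boltzmann entropy $S_B$ of Section~\ref{s:entropy} satisfies
\[
S_B(t)-S_B(0)=\int_0^t\!\!\int_{\T^3}\Big(\frac{\mathbb S:\nabla u}\theta+\frac{\kappa|\nabla\theta|^2}{\theta^2}\Big)\dd x\dd t'+O(h^2).
\]
\end{enumerate}
\end{theorem}

The Hamiltonians depend on the fluid and on $N$, but not on the solution. They are built for the purpose, and the theorem makes no claim about a fixed pair potential; see Section~\ref{s:scope}.

\subsection{Outline of this paper}

Section~\ref{s:micro} defines the model. In Section~\ref{s:cg} we eliminate the baths, for a general mechanical system. Section~\ref{s:generic} identifies the result as a GENERIC system with Boltzmann's entropy. Section~\ref{s:cont} takes the continuum limit and proves Theorem~\ref{main}. Section~\ref{s:disc} discusses related work, and the appendix contains two delayed proofs.

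\section{The microscopic system}\label{s:micro}

\subsection{A mechanical system coupled to $N$ finite heat baths}

System A has configuration $q\in\mathcal Q$, where $\mathcal Q$ is an open subset of a product of circles and lines. We are given smooth real functions on $\mathcal Q$,
\[
V,\quad G_i,\quad r_{ij},\quad \sigma_{ij},\quad \beta_{ij}=\beta_{ji}\qquad(1\le i,j\le N),\qquad\beta_{ii}=0 .
\]
Fix a large integer $\Lambda\ge\max(N,\dim\mathcal Q)$. With large absolute integers $c_1,c_2$, to be chosen in Section~\ref{s:cg}, set
\begin{equation}\label{par}
\begin{gathered}
L=\log\Lambda,\quad \eps=\Lambda^{-c_1},\quad \Omega=K=\eps^{-20},\quad \Delta=\eps^{10},\quad \tau=\pi\eps^{12},\quad\tau'=\eps^{18},\\
J=\lfloor L/\Delta\rfloor,\quad M=\Omega^{c_2},\quad n=JKM .
\end{gathered}
\end{equation}
The oscillators of bath $i$ are labeled by a band $1\le a\le J$, a mode $1\le k\le K$ and a copy $1\le m\le M$. We call $\alpha=(i,a)$ a \emph{ring}, and put $\Omega_a=\Omega\ee^{a\Delta}\in[\Omega,\Lambda\Omega]$.

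The bands carry weights $\lambda_a$ with $\frac1J\sum_a\lambda_a=1$. In regime (G), $\lambda_a=1$. In regime (P), $\lambda_a$ is a constant for $\sqrt L\le a\Delta\le L-\sqrt L$ and is zero otherwise.

Let $Q^m\in\R^{NJK}$ collect the oscillators of copy $m$. The total energy is
\begin{equation}\label{H}
H=\frac1N\Big(\frac12|\dot q|^2+V(q)+\frac1{2n}\sum_{m=1}^M\Big(|\dot Q^m|^2+\big|A^m(q)\big(Q^m-c^m(q)\big)\big|^2\Big)\Big),
\end{equation}
and the dynamics is given by the corresponding Newton equations. The pairs $(A^m,c^m)$ are independent samples of the following construction, in which all random choices are independent.

\paragraph{The frequency matrix.}
Fix an even $\phi\in C_c^\infty(-1,1)$ with $\sum_{l\in\Z}\phi(\cdot-l)^2=1$, and fix $\phi_0\in C_c^\infty(0,1)$ with $\int\phi_0=1$. For $\alpha=(i,a)$ and $\alpha'=(j,a')$ let
\[
b_{\alpha\alpha'}=\beta_{ij}\,\phi\Big(a-a'+\frac{G_i-G_j}\Delta\Big),\qquad
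\Xi_{\alpha\alpha'}(\gamma)=\tau^{-1/2}\sum_{l=0}^{\eps^{-13}-1}\pm\,\phi_0\Big(\frac{|\gamma|}{\eps\tau}-l\Big),\quad|\gamma|\le\pi .
\]
There is one fair random sign for each unordered pair $\{\alpha,\alpha'\}$ and each \emph{cell} $l$. The Fourier coefficients $\hat\Xi_{\alpha\alpha'}(k)=\frac1{2\pi}\int\Xi_{\alpha\alpha'}\ee^{-\ii k\gamma}\dd\gamma$ are real and even. Hence
\begin{equation}\label{A}
A=D+\eps\operatorname{diag}(k)+B,\qquad D=\operatorname{diag}(\ee^{G_i}\Omega_a),\qquad B_{\alpha k,\alpha'k'}=b_{\alpha\alpha'}\hat\Xi_{\alpha\alpha'}(k-k'),
\end{equation}
is a real symmetric matrix. We also write $G$ for the diagonal matrix with entries $G_i$.

\paragraph{The rest positions.}
Let $\chi_0$ be smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
\[
\chi(\varkappa)=\chi_0(\Lambda^{-10}\varkappa)-\chi_0(2\Lambda^{10}\varkappa),\qquad
\Gamma(r)=\frac2\pi\int_0^\infty\frac{\chi(\varkappa)}{\varkappa^3}\cos(\varkappa r)\dd\varkappa ,
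\]
so that $\chi=1$ on $[\Lambda^{-10},\Lambda^{10}]$. Let $\Phi(r)=\sqrt{2\Gamma(0)}\cos(\varkappa r+\varphi)$, where $\varphi$ is a uniform phase and $\varkappa$ has density proportional to $\chi(\varkappa)\varkappa^{-3}$. Then $\Phi$ is centered and $\E\,\Phi(r)\Phi(r')=\Gamma(r-r')$. With independent samples $\Phi_{\alpha kj}$, set
\begin{equation}\label{c}
c_{\alpha k}=\lambda_a^{1/2}\,\Omega_a^{-3/2}\sum_j\varsigma_{ij}\,\Phi_{\alpha kj}(\Omega_ar_{ij}),\qquad\varsigma_{ij}=\ee^{-G_i/2}\sigma_{ij}.
\end{equation}
Fourier inversion gives, for $\omega>0$ and $w\in\R$,
\begin{equation}\label{inv}
w^2\!\int_0^\infty\!\Gamma'''(wt)\sin(\omega t)\dd t=w\,\chi\Big(\frac\omega{|w|}\Big),\qquad
w^4\!\int_0^\infty\!\Gamma''''(wt)\cos(\omega t)\dd t=\omega w^2\chi\Big(\frac\omega{|w|}\Big),
\end{equation}
with both sides read as zero for $w=0$. These identities are the source of linear friction. A dyadic decomposition of $\chi$ also gives $\|\Gamma''\|_{L^\infty}+\|\Gamma'''\|_{L^1}\le CL$.

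\subsection{Temperatures and random initial data}

Define the complex amplitudes and the temperatures by
\[
\psi^m=A^m(Q^m-c^m)+\ii\dot Q^m,\qquad
\theta_{ia}=\frac1{2KM}\sum_{k,m}|\psi^m_{iak}|^2,\qquad\theta_i=\frac1J\sum_a\theta_{ia}.
\]
Then $NH=\frac12|\dot q|^2+V+\sum_i\theta_i$. Wherever the $A^m$ are invertible, Newton's equations read
\begin{align}
\dot\psi&=-\ii A\psi+\dot AA^{-1}\re\psi-A\dot c\qquad\text{for each copy},\label{psi}\\
\ddot q&=-\nabla V-\frac1n\sum_m\big\langle\re\psi^m,(\nabla A^m)(A^m)^{-1}\re\psi^m\big\rangle+\frac1M\sum_mF^m,\label{q}
\end{align}
where $F=\frac1{JK}\sum_{\alpha,k}(A\re\psi)_{\alpha k}\nabla c_{\alpha k}$.

Given $q(0)$ and temperatures $\theta_i^0$, we start the baths from
\begin{equation}\label{gibbs}
\psi^m_{iak}(0)=(\lambda_a\theta_i^0)^{1/2}g^m_{iak},
\end{equation}
where the real and imaginary parts of all $g^m_{iak}$ are independent standard Gaussians. In regime (G) this is the local Gibbs measure, proportional to $\exp(-n\sum_i\theta_i/\theta_i^0)\dd Q\dd\dot Q$. Boltzmann's constant is $1/(Nn)$.

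\subsection{The molecules}

Fix a radial $w\ge0$ on $\R^3$, supported in the unit ball and positive for $|z|\le\frac12$, with $\sqrt w$ smooth and $\int w=1$. Put $m_2=\int wz_1^2$, $m_4=\int wz_1^2z_2^2$, and
\begin{equation}\label{rho}
z_{ij}=\frac{x_i-x_j}h,\qquad w_{ij}=\frac{w(z_{ij})}{Nh^3},\qquad\rho_i=\sum_jw_{ij}.
\end{equation}
We abbreviate $e_i=e(\rho_i,y_i)$, and likewise $s_i,\mu_i,\zeta_i,\kappa_i$. Let $r$ be smooth, radial and compactly supported, with $r(z)=\frac12|z|^2$ for $|z|\le1$. System A has coordinates $q=(x_i,h^2y_i)_{i\le N}$, and for $j\neq i$ we set
\begin{equation}\label{mol}
\begin{aligned}
V&=\sum_i(e_i-y_i), & G_i&=\log y_i-s_i,\\
r_{ij}&=\rho_i^{2/3}r(z_{ij}), & \sigma_{ij}^2&=\frac{\mu_i\,w_{ij}}{m_4\rho_i^{10/3}},\\
r_{ii}&=\log\rho_i, & \sigma_{ii}^2&=\frac{\zeta_i}{\rho_i},\\
\beta_{ij}^2&=h^{-2}(\hat\kappa_i+\hat\kappa_j)w_{ij},\qquad & \hat\kappa_i&=\frac{\kappa_i}{m_2\rho_i^2}.
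\end{aligned}
\end{equation}
The nonnegative square roots $\sigma_{ij}$ and $\beta_{ij}$ are smooth. We take $\Lambda=2^{N^3}$ in regime (G) and $\Lambda=N^3$ in regime (P).

\begin{example}[Ideal gas]
For $e=c_v\theta$ and $s=c_v\log\theta-R_g\log\rho$ we get $V=(c_v-1)\sum_iy_i$ and $\ee^{G_i}=\rho_i^{R_g}y_i^{1-c_v}$. The frequencies of a molecule rise when its surroundings are compressed, and fall when $y_i$ grows.
\end{example}

\section{The coarse-grained system}\label{s:cg}

In this section System A is general. The coarse-grained equations are
\begin{subequations}\label{CG}
\begin{align}
\ddot q&=-\nabla V-\sum_i\theta_i\nabla G_i-\sum_{i,j}\sigma_{ij}^2\,\dot r_{ij}\nabla r_{ij},\label{CGq}\\
\dot\theta_i&=\dot G_i\theta_i+f_i+\sum_j\beta_{ij}^2(\theta_j-\theta_i),\qquad f_i:=\sum_j\sigma_{ij}^2\dot r_{ij}^2.\label{CGt}
\end{align}
\end{subequations}

\begin{definition}
Let $R\ge1$. A $C^2$ path $q\colon[0,t_*]\to\mathcal Q$ with $t_*\le R$ is \emph{admissible} if
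\begin{itemize}
\item $|q|,|\dot q|\le\Lambda$ and $|G_i|,|\dot G_i|\le R$ along the path;
\item the $\Lambda^{-1}$-neighborhood of the path lies in $\mathcal Q$, and there $|\nabla V|$ and the $C^3$ norms of all $G_i,r_{ij},\sigma_{ij},\beta_{ij}$ are at most $\Lambda$.
\end{itemize}
It is \emph{regular} if in addition $|\ddot q|\le\Lambda^{10}$.
\end{definition}

\begin{theorem}[Coarse-graining]\label{th:cg}
For $\Lambda\ge\Lambda_0(R)$ there is an event of probability at least $1-\ee^{-\Lambda}$, defined in terms of the couplings and the variables $g$, with the following property. Consider a solution of Newton's equations starting from \eqref{gibbs} with $\theta^0\in[R^{-1},R]^N$, and an interval $[0,t_*]$ on which $q$ is admissible. Then:
\begin{enumerate}
\item Equation \eqref{CGq} holds up to an error $\mathcal R$ with $\int_0^{t_*}|\mathcal R|^2\dd t\le\Lambda^{-2}$.
\item Let $\Theta$ solve \eqref{CGt} along $q$ with $\Theta(0)=\theta^0$. Put $\delta=\Lambda^{-1}$ in regime (P), and $\delta=\Lambda^{-1}+L^{-1}\sum_j\Theta_j(t)$ in regime (G). With $C=C(R)$,
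\[
|\theta_i-\Theta_i|\le C\delta,\qquad\frac1J\sum_a|\theta_{ia}-\Theta_i|\le C(\delta+L^{-1/2}\Theta_i).
\]
\end{enumerate}
\end{theorem}

We first study one copy of the baths along a prescribed, deterministic, regular path. A law of large numbers that is uniform over all such paths then allows us to insert the true path.

In this section $C$ depends only on $R$. We write $X\lesssim Y$ or $X=\cO(Y)$ if $|X|\le C\Lambda^cY$, where $c$ is an absolute constant independent of $c_1$ and $c_2$.

\subsection{Free evolution of the baths}

Each ring is coupled to at most $2N$ others, and a Toeplitz matrix is bounded by the supremum of its symbol. Therefore $\|B\|\lesssim\eps^{-6}$ and $\|\nabla B\|\lesssim\eps^{-16}$. Since $D\ge\ee^{-R}\Omega$, the matrix $A$ is invertible and
\begin{equation}\label{Abounds}
\|A-D\|\lesssim\eps\Omega,\qquad(\nabla A)A^{-1}=\nabla G+\cO(\eps).
\end{equation}

We use three propagators.
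\begin{itemize}
\item $\mathcal U(t,s)$ is the real-linear propagator of \eqref{psi} without the term $A\dot c$.
\item $U(t,s)$ is the complex-linear propagator of $\dot\psi=(-\ii A_\infty+\frac12\dot G)\psi$ in $\ell^2$. Here $A_\infty$ is given by \eqref{A} with $k$ ranging over $\Z$.
\item $P(t,s)$ is the propagator of the master equation
\begin{equation}\label{master}
\dot E_\alpha=(\mathcal LE)_\alpha:=\dot G_iE_\alpha+\sum_{\alpha'}b_{\alpha\alpha'}^2(E_{\alpha'}-E_\alpha).
\end{equation}
\end{itemize}
For $0\le s\le t\le t_*$ the first two are bounded by $C$ in $\ell^2$. The third is nonnegative and bounded by $C$ in $\ell^1$. Let $\be_{\alpha k}$ be the basis vectors, $\Pi_\alpha$ the projection onto ring $\alpha$, and $\mathsf T$ the shift $k\mapsto k+1$.

\begin{lemma}\label{l:prop}
Along a regular path, for every ring $\alpha=(i,a)$:
\begin{enumerate}
\item[(a)] $\displaystyle\frac1K\sum_{k=1}^K\ \sup_{s\le t,\ |z|=1}\big|\mathcal U(t,s)(z\be_{\alpha k})-zU(t,s)\be_{\alpha k}\big|\lesssim\eps^{1/2}$.
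\item[(b)] $U(t,s)\be_{\alpha k}=\ee^{-\ii\eps k(t-s)}\,\mathsf T^kU(t,s)\be_{\alpha0}$.
\item[(c)] If $t-s\le\tau'$, then $U(t,s)\be_{\alpha k}=\ee^{-\ii\omega_{\alpha k}(t)(t-s)}\be_{\alpha k}+\cO(\eps^{12})$, where $\omega_{\alpha k}=\ee^{G_i}\Omega_a+\eps k$.
\item[(d)] $\displaystyle\sum_{\alpha'}\Big|\E\,|\Pi_{\alpha'}U(t,s)\be_{\alpha k}|^2-P_{\alpha'\alpha}(t,s)\Big|\lesssim\eps$.
\end{enumerate}
Parts (a)--(c) hold for every choice of the signs.
\end{lemma}

The proof is in Appendix~\ref{app:prop}. Part (d) holds because a wave travels around its ring and keeps meeting fresh signs. Part (b) removes memory, through the bound
\begin{equation}\label{dir}
\Big|\frac1K\sum_{k=1}^K\ee^{\ii\eps kt}\Big|\le\frac C{K\eps\tau'}=C\eps\qquad\text{for }\tau'\le|t|\le2R .
\end{equation}

\subsection{Mean energies and forces}

For one copy write $\theta_\alpha^{(1)}=\frac1{2K}\sum_k|\psi_{\alpha k}|^2$ and $\Upsilon_i=\frac1{JK}\sum_{a,k}\psi_{iak}^2$. Set
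\[
\chi_{ij}=\chi\big(\ee^{G_i}/|\dot r_{ij}|\big),\qquad\tilde f_i=\sum_j\sigma_{ij}^2\dot r_{ij}^2\chi_{ij}.
\]

\begin{proposition}\label{p:mean}
Let $\psi$ solve \eqref{psi} and \eqref{gibbs} along a deterministic regular path. Let $E$ solve $\dot E_{ia}=(\mathcal LE)_{ia}+\lambda_a\tilde f_i$ with $E_{ia}(0)=\lambda_a\theta^0_i$. Then
\[
\frac1J\sum_\alpha|\E\theta_\alpha^{(1)}-E_\alpha|\lesssim\eps^{1/2},\qquad|\E\Upsilon_i|\lesssim\eps^{1/2}.
\]
Moreover $|\E F|\le\Lambda^8$ at all times, and
\[
\E F=-\sum_{i,j}\sigma_{ij}^2\chi_{ij}\dot r_{ij}\nabla r_{ij}+\cO(\eps^{1/2})\qquad\text{for }t\ge\tau' .
\]
\end{proposition}

\begin{proof}
The function $\tilde\psi=\psi-\ii\dot c$ solves \eqref{psi} with $-\ii\ddot c$ in place of $-A\dot c$. Hence
\begin{equation}\label{duh}
\tilde\psi(t)=\mathcal U(t,0)\psi(0)+\mathcal U(t,0)(-\ii\dot c(0))+\int_0^t\mathcal U(t,s)(-\ii\ddot c(s))\dd s .
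\end{equation}
The three objects $\mathcal U$, $\psi(0)$ and $c$ are independent, and the components of $\psi(0)$ and $c$ are independent and centered. We have $\re\tilde\psi=\re\psi$ and $|\dot c_{\alpha k}|\lesssim\Omega^{-1/2}$. In computing $\theta^{(1)}_\alpha$ and $\Upsilon_i$ we may therefore replace $\psi$ by $\tilde\psi$ and drop the second term of \eqref{duh}.

\emph{Step 1: Kernels.} Differentiating \eqref{c} gives
\begin{align*}
\mathcal K_\alpha(s,s')&:=\E\,\ddot c_{\alpha k}(s)\ddot c_{\alpha k}(s')\\
&=\lambda_a\Omega_a\sum_j(\varsigma_{ij}\dot r_{ij}^2)(s)\,(\varsigma_{ij}\dot r_{ij}^2)(s')\,\Gamma''''\big(\Omega_a(r_{ij}(s)-r_{ij}(s'))\big)+\cO(1),\\
\mathcal K'_\alpha(t,s)&:=\ee^{G_i(t)}\Omega_a\,\E\,\nabla c_{\alpha k}(t)\,\ddot c_{\alpha k}(s)\\
&=\lambda_a\Omega_a\sum_j(\ee^{G_i}\varsigma_{ij}\nabla r_{ij})(t)\,(\varsigma_{ij}\dot r_{ij}^2)(s)\,\Gamma'''\big(\Omega_a(r_{ij}(t)-r_{ij}(s))\big)+\cO(1).
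\end{align*}
Neither kernel depends on $k$. Also $|\Gamma^{(l)}(r)|\lesssim(1+r^2)^{-1}$ for $l\le5$.

Let $\Psi$ be a primitive of $r\mapsto\Omega_a|\Gamma^{(l)}(\Omega_a(r_0-r))|$ with $|\Psi|\le\|\Gamma^{(l)}\|_{L^1}$. Integration by parts gives
\[
\int\dot r_{ij}^2\,\Psi'(r_{ij})\dd s=\big[\dot r_{ij}\Psi(r_{ij})\big]-\int\ddot r_{ij}\Psi(r_{ij})\dd s\lesssim1 .
\]
Consequently
\begin{equation}\label{L1}
\sup_s\int\big(|\mathcal K_\alpha(s,s')|+|\mathcal K'_\alpha(s,s')|\big)\dd s'\lesssim1,
\end{equation}
although the kernels themselves are of size $\Omega$. By \eqref{L1} and Lemma~\ref{l:prop}(a), replacing $\mathcal U$ by $U$ in the expectations below costs $\cO(\eps^{1/2})$.

For $s\ge\tau'$ we claim that
\begin{equation}\label{local}
\begin{aligned}
\int_{s-\tau'}^s\mathcal K_\alpha(s,s')\cos\big(\omega_{\alpha k}(s)(s-s')\big)\dd s'&=\lambda_a\tilde f_i(s)+\cO(\eps),\\
\int_{s-\tau'}^s\mathcal K'_\alpha(s,s')\sin\big(\omega_{\alpha k}(s)(s-s')\big)\dd s'&=\lambda_a\sum_j(\sigma_{ij}^2\chi_{ij}\dot r_{ij}\nabla r_{ij})(s)+\cO(\eps).
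\end{aligned}
\end{equation}
Freeze the coefficients at time $s$, and replace $r_{ij}(s)-r_{ij}(s')$ by $\dot r_{ij}(s)(s-s')$. This costs $\cO(\Omega^2\tau'^3)=\cO(\eps^{14})$. Next substitute $t'=\Omega_a(s-s')$ and extend the integral to $t'\in(0,\infty)$. By the decay of $\Gamma^{(l)}$ and the factors $\dot r_{ij}^2$, this costs $\cO(1/(\Omega\tau'))=\cO(\eps^2)$, uniformly in $\dot r_{ij}$. Now \eqref{local} follows from \eqref{inv} with $\omega=\omega_{\alpha k}/\Omega_a=\ee^{G_i}+\cO(\eps)$, since $|\varkappa\chi'(\varkappa)|\le C$.

\emph{Step 2: Energies.} Let $\mathsf m=\sum_\alpha\mathsf m_\alpha\Pi_\alpha$ with real $|\mathsf m_\alpha|\le1$. Up to $\cO(\eps^{1/2})$, the quantity $\frac1J\sum_\alpha\mathsf m_\alpha\E\theta^{(1)}_\alpha(t)$ equals
\begin{multline*}
\frac1{JK}\sum_{\alpha,k}\Big(\lambda_a\theta_i^0\,\E\langle U(t,0)\be_{\alpha k},\mathsf mU(t,0)\be_{\alpha k}\rangle\\
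+\int_0^t\!\!\int_0^s\mathcal K_\alpha(s,s')\,\E\re\langle U(t,s)\be_{\alpha k},\mathsf mU(t,s')\be_{\alpha k}\rangle\dd s'\dd s\Big).
\end{multline*}
The shift $\mathsf T$ commutes with $\mathsf m$. So by Lemma~\ref{l:prop}(b), the second inner product depends on $k$ only through the factor $\ee^{\pm\ii\eps k(s-s')}$. By \eqref{dir} and \eqref{L1}, the region $s-s'\ge\tau'$ contributes $\cO(\eps)$. The region $s\le\tau'$ contributes $\cO(\tau')$.

In the remaining region, Lemma~\ref{l:prop}(c) turns the real part of the inner product into
\[
\cos\big(\omega_{\alpha k}(s)(s-s')\big)\,\langle U(t,s)\be_{\alpha k},\mathsf mU(t,s)\be_{\alpha k}\rangle+\cO(\eps^{12}).
\]
By \eqref{local} and Lemma~\ref{l:prop}(d), the whole expression becomes Duhamel's formula for $\frac1J\sum_\alpha\mathsf m_\alpha E_\alpha(t)$. Taking the supremum over $\mathsf m$ proves the first claim.

For $\Upsilon_i$ the inner product is replaced by the bilinear product. The initial data then contribute zero, because $\E g^2=0$. In the double integral the $k$-dependence is the factor $\ee^{-\ii\eps k(2t-s-s')}$. By \eqref{dir}, only $s,s'\in[t-\tau',t]$ matters, and this region contributes $\cO(\tau')$ by \eqref{L1}.

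\emph{Step 3: The force.} By \eqref{Abounds}, $A\be_{\alpha k}=\ee^{G_i}\Omega_a(\be_{\alpha k}+\cO(\eps))$. Put $\mathsf u_{\alpha k}(t,s)=\E\re\big(-\ii\,U(t,s)\be_{\alpha k}\big)_{\alpha k}$. Then \eqref{duh} gives
\[
\E F(t)=\frac1{JK}\sum_{\alpha,k}\Big(\mathcal K''_\alpha(t)\,\mathsf u_{\alpha k}(t,0)+\int_0^t\mathcal K'_\alpha(t,s)\,\mathsf u_{\alpha k}(t,s)\dd s\Big)+\cO(\eps^{1/2}),
\]
where $\mathcal K''_\alpha(t)=\ee^{G_i(t)}\Omega_a\E\,\nabla c_{\alpha k}(t)\dot c_{\alpha k}(0)=\cO(1)$. By Lemma~\ref{l:prop}(b) and \eqref{dir}, the average of $\mathsf u_{\alpha k}(t,s)$ over $k$ is $\cO(\eps)$ when $t-s\ge\tau'$. Otherwise
\[
\mathsf u_{\alpha k}(t,s)=-\sin\big(\omega_{\alpha k}(t)(t-s)\big)+\cO(\eps^{12}).
\]
For $t\ge\tau'$, the formula for $\E F$ now follows from \eqref{local} and $\frac1J\sum_a\lambda_a=1$.

We have $|\dot r_{ij}|\le\Lambda^2$, so this formula gives $|\E F|\le\Lambda^7+1$. For $t<\tau'$, the same freezing of coefficients bounds $|\E F|$ by
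\[
1+CN^2\Lambda^2\cdot\Lambda\cdot\Lambda^2\big(\|\Gamma'''\|_{L^1}+\|\Gamma''\|_{L^\infty}\big)\le CL\Lambda^7\le\Lambda^8 .\qedhere
\]
\end{proof}

We now fix $c_1\ge2$ so large that all errors $\cO(\eps^{1/2})$ in this section are at most $\Lambda^{-5}$ for $\Lambda\ge\Lambda_0(R)$.

\subsection{Derivation of the coarse-grained equations}

\begin{proof}[Proof of Theorem~\ref{th:cg}]
\emph{Step 1: A uniform law of large numbers.} Consider triples consisting of a time $t$, a regular path on $[0,t]$, and $\theta^0\in[R^{-1},R]^N$. Let $Y$ be one of $\theta^{(1)}_\alpha(t)$, $\Upsilon_i(t)$, or a component of $F(t)$. Below, $c$ denotes absolute constants independent of $c_2$.

Equation \eqref{psi} is linear and $\|\mathcal U\|\le C$. Its coefficients and their derivatives with respect to $(q,\dot q)$ are bounded by $\Omega^c$. By Duhamel's formula, $|Y|\le\Omega^c(1+|g|^2)$, where $g$ collects the Gaussians of the copy. Likewise, $Y$ changes by at most $\Omega^c(1+|g|^2)\eta$ when $t$, $\theta^0$ and the path, in $C^1$ on the common interval, change by at most $\eta\le\Lambda^{-1}$.

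Take $\eta$ to be a sufficiently large negative power of $\Omega$. Since $|\ddot q|\le\Lambda^{10}$, recording $t$, $\theta^0$ and the values of $(q,\dot q)$ on a fine grid divides the triples into at most $\exp(\Omega^c)$ classes of diameter $\eta$. Choose one representative in each class.

We use Bernstein's inequality \cite[Sec.~2.8]{Ver18}. If $Y^m$ are independent copies of $Y$ with $\E\exp(|Y|/\nu)\le2$, their average differs from $\E Y$ by more than $\epsilon\le\nu$ with probability at most $2\exp(-c_0M\epsilon^2/\nu^2)$, for an absolute $c_0>0$. This applies with $\nu=\Omega^c$ to every observable at every representative, and also to $|g|^2$.

Fix $c_2$ so large that the union bound is less than $\ee^{-\Lambda}$. On the complementary event,
\begin{equation}\label{lln}
\Big|\frac1M\sum_mY^m-\E Y\Big|\le\eps\qquad\text{for all observables and all triples}.
\end{equation}
In particular \eqref{lln} applies to the true path as long as it is regular. Here $\E Y$ is the deterministic functional of Proposition~\ref{p:mean}, evaluated at that path.

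\emph{Step 2: The force.} Suppose that the true path is regular on $[0,t]$. Since $\sum_i\tilde f_i\le\Lambda^8$, Proposition~\ref{p:mean} and \eqref{lln} give $\sum_i\theta_i\le C\Lambda^8$. Use \eqref{Abounds}, the identity $(\re\psi)^2=\frac12|\psi|^2+\frac12\re\psi^2$, and the bound on $\Upsilon_i$. Then \eqref{q} becomes
\[
\ddot q=-\nabla V-\sum_i\theta_i\nabla G_i+\E F+\cO(\eps^{1/2}).
\]
Thus $|\ddot q(t)|\le C\Lambda^9\le\frac12\Lambda^{10}$. The same bound holds at $t=0$, because the initial acceleration depends only on $q(0)$ and $\psi(0)$, so we may apply \eqref{lln} to the constant path. By continuity the true path is regular on all of $[0,t_*]$.

If $\chi_{ij}\ne1$, then $|\dot r_{ij}|\le C\Lambda^{-10}$. Replacing $\chi_{ij}$ by $1$ therefore changes the force by at most $C\Lambda^{-5}$, and $\sum_i\tilde f_i$ by at most $C\Lambda^{-16}$. So $|\mathcal R|\le C\Lambda^{-5}$ for $t\ge\tau'$, and $|\mathcal R|\le C\Lambda^{10}$ before. This proves part 1.

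\emph{Step 3: Summing over the bands.} By Proposition~\ref{p:mean} and \eqref{lln}, it remains to prove part 2 with $E_{ia}$ in place of $\theta_{ia}$. Let $\bar P$ be the propagator of \eqref{CGt} without $f_i$.

By the Feynman--Kac formula, $P$ is the transition kernel of a jump process with symmetric rates $b^2_{\alpha\alpha'}$, weighted by $\exp\int\dot G_{i(t)}\dd t$. If the band index ranged over all of $\Z$, then $\sum_{a'}b_{\alpha\alpha'}^2=\beta_{ij}^2$. The molecule index would then be the jump process of $\bar P$, both forward and backward in time.

Each jump changes $a\Delta+G_i$ by at most $\Delta$, and between jumps this quantity moves by at most $R^2$ in total. The expected number of jumps is $\cO(1)$, so there are at most $1/\Delta$ jumps, except with probability $\cO(\Delta)$. Outside this event the band index moves by at most $d_0=(R+1)^2/\Delta$. Hence
\begin{align}
\sum_aP_{ia,ja'}&=\bar P_{ij}+\cO(\Delta)&&\text{if }d_0<a'\le J-d_0,\label{col}\\
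\sum_{a'}P_{ia,ja'}\lambda_{a'}&=\lambda_a\bar P_{ij}+\cO(\Delta)&&\text{if $\lambda$ is constant on }[a-d_0,a+d_0]\subset[1,J].\label{row}
\end{align}
The bands excluded in \eqref{col} have total weight $\frac1J\sum\lambda_{a'}\le C/L$ in regime (G). In regime (P) their weight is zero. Since
\[
\sum_j\Big(\theta^0_j+\int_0^tf_j\dd s\Big)\le C\sum_j\Theta_j(t),
\]
Duhamel's formula and \eqref{col} give $|\frac1J\sum_aE_{ia}-\Theta_i|\le C\delta$.

By \eqref{row}, $|E_{ia}-\Theta_i|\le CL^{-1/2}\Theta_i+\Lambda^{-1}$ for all but a fraction $CL^{-1/2}$ of the bands. Subtracting these from the total shows that the other bands contribute at most $C(\delta+L^{-1/2}\Theta_i)$ to $\frac1J\sum_aE_{ia}$. This proves part 2.
\end{proof}

\section{GENERIC}\label{s:generic}

\subsection{Reformulation in GENERIC form}

On the states $(q,v,\theta)$, with $v=\dot q$ and $\theta_i>0$, define
\[
\mathcal E=\tfrac12|v|^2+V(q)+\sum_i\theta_i,\qquad\mathcal S=\sum_iS_i,\qquad S_i=\log\theta_i-G_i(q).
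\]
Let $\mathbb J$ be the Poisson operator that, in the coordinates $(q,v,S)$, is canonical in $(q,v)$ and has the $S_i$ as Casimirs. For a covector $\mathsf x=(\xi,\eta,\varphi)$ dual to $(q,v,\theta)$, define the symmetric operator $\mathbb K\ge0$ by
\[
\langle\mathsf x,\mathbb K\mathsf x\rangle=\sum_{i,j}\theta_i\sigma_{ij}^2\big(\nabla r_{ij}\cdot(\eta-\varphi_iv)\big)^2+\frac12\sum_{i,j}\beta_{ij}^2\theta_i\theta_j(\varphi_i-\varphi_j)^2 .
\]

\begin{proposition}
We have $\mathbb J\,\mathrm D\mathcal S=0$ and $\mathbb K\,\mathrm D\mathcal E=0$. The system \eqref{CG} is the GENERIC equation with vector field $\mathbb J\,\mathrm D\mathcal E+\mathbb K\,\mathrm D\mathcal S$.
\end{proposition}

\begin{proof}
The first identity holds by definition. The second holds because $\mathrm D\mathcal E$ has $\eta=v$ and $\varphi_i=1$. Since $\theta_i=\ee^{S_i+G_i}$, the Hamiltonian part is $\dot q=v$, $\dot v=-\nabla V-\sum_i\theta_i\nabla G_i$, $\dot\theta_i=\dot G_i\theta_i$. The covector $\mathrm D\mathcal S$ has $\eta=0$ and $\varphi_i=1/\theta_i$, so
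\[
\langle\mathsf x,\mathbb K\,\mathrm D\mathcal S\rangle=-\sum_{i,j}\sigma_{ij}^2\dot r_{ij}\nabla r_{ij}\cdot\eta+\sum_i\varphi_i\Big(f_i+\sum_j\beta_{ij}^2(\theta_j-\theta_i)\Big).
\]
These are the remaining terms of \eqref{CG}.
\end{proof}

\subsection{Interpretation of the entropy}\label{s:entropy}

Push Liouville measure forward under the coarse-graining map $(q,\dot q,Q,\dot Q)\mapsto(q,\dot q,\theta)$. The \emph{Boltzmann entropy} $S_B$ is $1/(Nn)$ times the logarithm of the resulting density.

\begin{lemma}\label{l:SB}
At configurations $q$ on admissible paths, and for $\theta_i$ in a compact subset of $(0,\infty)$,
\[
S_B=\frac1N\mathcal S+\mathrm{const}+O(\Lambda^{-1}),
\]
where the constant does not depend on the state.
\end{lemma}

\begin{proof}
The change of variables $(Q^m,\dot Q^m)\mapsto\psi^m$ has Jacobian $\det A^m$, and $2n\theta_i$ is the squared norm of a vector in $\mathbb C^n$. So the density is a constant times $\prod_i\theta_i^{n-1}\prod_m(\det A^m)^{-1}$. By \eqref{Abounds}, $\log\det A^m=JK\big(\sum_iG_i+\mathrm{const}+\cO(\eps)\big)$.
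\end{proof}

\section{The continuum limit}\label{s:cont}

From now on System A is given by \eqref{mol}. Constants may depend on the fluid solution, but not on $N$.

\subsection{The particle equations}

Write $v_i=\dot x_i$ and $\nabla_{ij}\eta=(\eta_i-\eta_j)/h$. Define the discrete divergence, shear and dissipation by
\begin{gather*}
\mathsf d_i(\eta)=-\frac1{\rho_iNh^3}\sum_j\nabla w(z_{ij})\cdot\nabla_{ij}\eta,\qquad
\mathsf s_{ij}(\eta)=z_{ij}\cdot\nabla_{ij}\eta-\tfrac13|z_{ij}|^2\mathsf d_i(\eta),\\
\mathcal D_i(v,\eta)=\frac{\mu_i}{m_4\rho_i^2}\sum_jw_{ij}\mathsf s_{ij}(v)\mathsf s_{ij}(\eta)+\frac{\zeta_i}{\rho_i}\mathsf d_i(v)\mathsf d_i(\eta).
\end{gather*}
Then $\dot\rho_i=-\rho_i\mathsf d_i(v)$, and $\dot r_{ij}=\rho_i^{2/3}\mathsf s_{ij}(v)$ for $j\neq i$ and $|z_{ij}|\le1$.

Let $\Theta$ be as in Theorem~\ref{th:cg}. From here on $S_i=\log\Theta_i-G_i$, and we put
\[
Z_i=(\rho_i,y_i,S_i),\qquad W(\rho,y,S)=e(\rho,y)-y+y\,\ee^{S-s(\rho,y)} .
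\]
Then $\Theta_i=W_S(Z_i)$. For all test vectors $\eta$, the microscopic solution satisfies
\begin{subequations}\label{part}
\begin{align}
\sum_i\dot v_i\cdot\eta_i&=\sum_i\Big(\rho_iW_\rho(Z_i)\mathsf d_i(\eta)-\mathcal D_i(v,\eta)+\mathcal R^x_i\cdot\eta_i\Big),\label{pv}\\
h^4\ddot y_i&=-W_y(Z_i)+h^2\mathcal R_i^y,\label{py}\\
\Theta_i\dot S_i&=\mathcal F_i:=\mathcal D_i(v,v)+\sum_j\beta_{ij}^2(\Theta_j-\Theta_i).\label{pS}
\end{align}
\end{subequations}
Here $(\mathcal R^x,\mathcal R^y)=\mathcal R-\sum_i(\theta_i-\Theta_i)\nabla G_i$.

On the surface $S=s(\rho,y)$ the Gibbs relation gives
\begin{equation}\label{W1}
W_\rho=p(\rho,y)/\rho^2,\qquad W_y=0,\qquad W_S=y .
\end{equation}
On this surface the Hessian of $W$ in $(y,S)$ is the quadratic form
\begin{equation}\label{W2}
(y',S')\mapsto\frac1y\Big((c_v-1)y'^2+\big(y'+y(S'-s_\theta y')\big)^2\Big).
\end{equation}
It is positive definite because $c_v>1$.

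\subsection{Consistency}

Let $(\rho^h,u^h,\theta^h)$ be smooth fields satisfying the continuity equation, with $\rho^h(0)=\rho(0)$. Let $X^h$ be the flow of $u^h$ starting from $X_0$. These fields define a \emph{reference motion}
\begin{gather*}
\bar x_i=X^h(t,\ell_i),\qquad\bar v_i=u^h(t,\bar x_i),\qquad\bar y_i=\bar\Theta_i=\theta^h(t,\bar x_i),\\
\bar\rho_i=\rho_i(\bar x),\qquad\bar S_i=s(\bar\rho_i,\bar y_i).
\end{gather*}
A bar will always denote evaluation on this motion. By \eqref{W1}, $W_y(\bar Z_i)=0$.

\begin{lemma}\label{l:cons}
There are such fields, equal to $(\rho,u,\theta)$ at $t=0$ and within $O(h^2)$ of it in every $C^l$ norm, with the following property. The reference motion satisfies $\bar\rho_i=\rho(t,\bar x_i)+O(h^2)$, and it solves \eqref{pv} (without $\mathcal R^x$) and \eqref{pS} up to errors $O(h^4)$ for each $i$.
\end{lemma}

\begin{proof}
First let $\mathsf y=(\rho,u,\theta)$ be any smooth triple with $\rho,\theta>0$ that satisfies the continuity equation with the given initial density. Consider its reference motion. For $F$ smooth and compactly supported in its second argument,
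\begin{equation}\label{quad}
\frac1{Nh^3}\sum_jF\Big(\bar x_j,\frac{x-\bar x_j}h\Big)=\int F(x-hz,z)\rho(x-hz)\dd z+O(h^l)\quad\text{for every }l .
\end{equation}
Indeed, as a function of $\ell_j$ the summand is periodic, with derivatives of order $l'$ of size $h^{-l'}$. By Poisson summation the error is $O(h^{-3}(N^{-1/3}/h)^{l'})$ for every $l'\geq4$, and $N^{-1/3}/h=N^{-1/30}$.

The force on molecule $i$ in \eqref{pv} is $-\frac1{Nh^4}\sum_j(\Sigma_{ij}-\Sigma_{ji})$, where
\[
\Sigma_{ij}=\frac{\mu_i}{m_4\rho_i^2}w(z_{ij})\mathsf s_{ij}(v)z_{ij}+\Big(W_\rho(Z_i)-\frac{\zeta_i}{\rho_i^2}\mathsf d_i(v)+\frac{\mu_i}{3m_4\rho_i^3}\sum_lw_{il}|z_{il}|^2\mathsf s_{il}(v)\Big)\nabla w(z_{ij}).
\]
The conduction term in \eqref{pS} has the same form, with $\Sigma'_{ij}=\hat\kappa_iw(z_{ij})\nabla_{ij}\Theta$ in place of $\Sigma_{ij}$.

Replace the sums in $\bar\Sigma_{ij}$ by integrals using \eqref{quad}, and write $\nabla_{ij}\bar v$ as $(u(x)-u(x-hz))/h$. Up to negligible errors, $\bar\Sigma_{ij}=\Sigma(\bar x_i,\bar z_{ij},h)$. The function $\Sigma$ is smooth, including at $h=0$, and satisfies $\Sigma(x,-z,-h)=-\Sigma(x,z,h)$. By \eqref{quad} again, the force is the value at $x=\bar x_i$ of
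\[
-\frac1h\int\Big(\Sigma(x,z,h)\rho(x-hz)-\Sigma(x+hz,z,h)\rho(x+hz)\Big)\dd z .
\]
This expression is smooth and even in $h$. At $h=0$ it equals $\rho^{-1}\dv\big(\rho^2\int\Sigma(x,z,0)\otimes z\dd z\big)$.

At $h=0$ we have $\mathsf d=\dv u$ and $\mathsf s=z\cdot\mathbb D^0u\,z$. Moreover
\[
\int\nabla w\otimes z\dd z=-I,\qquad\int w\,(z\cdot\mathbb D^0u\,z)\,z\otimes z\dd z=2m_4\mathbb D^0u .
\]
Together with \eqref{W1}, this gives $\rho^2\int\Sigma\otimes z\dd z=\mathbb S-pI$.

In the same way, the conduction term and the quantities $\bar\rho_i$, $\dot{\bar\rho}_i$ and $\bar{\mathcal D}_i(\bar v,\bar v)$ are given by functions that are smooth and even in $h$. Their values at $h=0$ are $\rho^{-1}\dv(\kappa\nabla\theta)$, $\rho$, $-\rho\dv u$ and $\rho^{-1}\mathbb S:\nabla u$. The residuals in \eqref{pv} and \eqref{pS} are therefore
\[
\mathcal N_0[\mathsf y]+h^2\mathcal N_2[\mathsf y]+O(h^4).
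\]
Here $\mathcal N_0=0$ is the pair of momentum and entropy equations in \eqref{NSF}, divided by $\rho$, and $\mathcal N_2$ is a smooth differential expression. The error is uniform on bounded sets of smooth triples with $\rho$ and $\theta$ bounded below.

Now let $\mathsf y$ be the given solution. Solve, with zero initial data,
\[
\partial_t\rho_1+\dv(\rho_1u+\rho u_1)=0,\qquad\mathrm D\mathcal N_0[\mathsf y](\rho_1,u_1,\theta_1)=-\mathcal N_2[\mathsf y].
\]
This is a linear transport equation coupled to a strongly parabolic system for $(u_1,\theta_1)$, with smooth coefficients and couplings of at most first order. In the $H^l$ energy estimate the couplings are absorbed by the dissipation, after an integration by parts when the derivative falls on $\rho_1$. So there is a smooth solution on $[0,T]$.

Put $u^h=u+h^2u_1$ and $\theta^h=\theta+h^2\theta_1$. The density transported by $u^h$ is $\rho^h=\rho+h^2\rho_1+O(h^4)$, and the terms of order $h^2$ in the residual cancel.
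\end{proof}

\subsection{Stability}

Write $i\sim j$ if $|\bar x_i(t)-\bar x_j(t)|\le2h$ for some $t\in[0,T]$. The maps $X^h(t,\cdot)$ are uniformly bi-Lipschitz. Hence $i\sim j$ implies $|\bar z_{ij}|\le C$ at all times, and each $i$ has at most $CNh^3$ such neighbors. Define
\[
\|\eta\|^2=\frac1N\sum_i|\eta_i|^2,\qquad[\eta]_i^2=\frac1{Nh^3}\sum_{j\sim i}|\nabla_{ij}\eta|^2,\qquad[\eta]^2=\frac1N\sum_i[\eta]_i^2 .
\]

\begin{lemma}[Discrete Korn inequality]\label{l:korn}
For large $N$, all $t\in[0,T]$, and all $\eta_i\in\R^3$ and $\nu_i\in\R$,
\[
[\eta]^2+\|\nu\|^2\le\frac CN\sum_{i,j}\bar w_{ij}\big(\bar z_{ij}\cdot\nabla_{ij}\eta-\nu_i|\bar z_{ij}|^2\big)^2 .
\]
\end{lemma}

The proof is in Appendix~\ref{app:korn}. Taking $\nu_i=\frac13\bar{\mathsf d}_i(\eta)$, and then $\nu=0$ and $\eta=(\vartheta,0,0)$, we obtain
\begin{equation}\label{coer}
\frac1N\sum_i\bar{\mathcal D}_i(\eta,\eta)\ge c[\eta]^2,\qquad\frac1N\sum_{i,j}\bar w_{ij}|\nabla_{ij}\vartheta|^2\ge c[\vartheta]^2 .
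\end{equation}

\begin{proof}[Proof of Theorem~\ref{main}]
Put $\xi=x-\bar x$, $\eta=v-\bar v$, $\upsilon=y-\bar y$ and $\vartheta=\Theta-\bar y$. At $t=0$ these vanish, $Z=\bar Z$, and $\dot\upsilon_i=O(h^2)$. Let $[0,t_*]\subset[0,T]$ be the maximal interval on which the solution exists and
\begin{equation}\label{boot}
|\xi_i|+|\eta_i|+|Z_i-\bar Z_i|+h^2|\dot\upsilon_i|\le h^2\qquad\text{for all }i .
\end{equation}
For large $N$ this interval has positive length.

\emph{Step 1: Elimination of the baths.} Under \eqref{boot}, $w_{ij}=0$ unless $i\sim j$. The quantities $\rho_i,y_i,\Theta_i$ stay in a compact subset of $(0,\infty)$. For $i\sim j$, the quotients $\nabla_{ij}v$ and $\nabla_{ij}\Theta$ are bounded. Hence $G_i$ and $\dot G_i$ are bounded, and $|q|+|\dot q|\le CN^{1/2}$.

Each derivative in $q$ of the functions \eqref{mol} costs at most $Ch^{-2}$. So $|\nabla V|\le CNh^{-2}$, and the other functions have $C^3$ norms at most $Ch^{-7}$, also in the $\Lambda^{-1}$-neighborhood of the path. As $\Lambda\ge N^3$, the path is admissible for an integer $R$ that depends only on the fluid solution.

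By Markov's inequality and the Borel--Cantelli lemma, almost every choice of couplings has the following property. For every integer $R$ and all large $N$, the event of Theorem~\ref{th:cg} has conditional probability at least $1-\ee^{-\Lambda/2}\ge1-\ee^{-N}$. We work on this event.

In both regimes $\delta\le CN^{-2}$. The gradients of the $G_j$ with respect to the coordinates of one molecule sum to at most $Ch^{-2}$ in absolute value. Since $h^{-2}N^{-2}\le h^4$,
\begin{equation}\label{res}
|\theta_i-\Theta_i|\le CN^{-2},\qquad\int_0^{t_*}\big(\|\mathcal R^x\|^2+\|\mathcal R^y\|^2\big)\dd t\le Ch^8 .
\end{equation}

\emph{Step 2: A relative energy.} Let $W(Z|\bar Z)=W(Z)-W(\bar Z)-\mathrm DW(\bar Z)(Z-\bar Z)$, and set
\[
Y=\frac1N\sum_i\Big(|\xi_i|^2+\tfrac12|\eta_i|^2+\tfrac12h^4\dot\upsilon_i^2+W(Z_i|\bar Z_i)+h^4\ddot{\bar y}_i\upsilon_i\Big)+C_1\big([\xi]^2+h^8\big).
\]
Since $z_{ij}-\bar z_{ij}=\nabla_{ij}\xi$, we have $|\rho_i-\bar\rho_i|\le C[\xi]_i$. By \eqref{W2}, for a large fixed $C_1$ the functional $Y$ is comparable to
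\[
\|\xi\|^2+\|\eta\|^2+h^4\|\dot\upsilon\|^2+\|Z-\bar Z\|^2+[\xi]^2+h^8 .
\]
Also $|\vartheta_i|\le C|Z_i-\bar Z_i|$ and $Y(0)\le Ch^8$.

Put $\mathsf r_i=|Z_i-\bar Z_i|+[\xi]_i$, so that $\|\mathsf r\|^2\le CY$. All the coefficients in \eqref{part} are smooth, and $\nabla_{ij}v$ is bounded. The Cauchy--Schwarz inequality over $j\sim i$ therefore gives
\begin{equation}\label{lip}
\begin{aligned}
\big|\rho_iW_\rho(Z_i)\mathsf d_i(\eta)-\bar\rho_iW_\rho(\bar Z_i)\bar{\mathsf d}_i(\eta)\big|+\big|\mathcal D_i(v,\eta)-\bar{\mathcal D}_i(v,\eta)\big|&\le C\mathsf r_i[\eta]_i,\\
|\dot\rho_i-\dot{\bar\rho}_i|+\big|\mathcal D_i(v,v)-\bar{\mathcal D}_i(\bar v,\bar v)\big|&\le C(\mathsf r_i+[\eta]_i).
\end{aligned}
\end{equation}
Subtract from \eqref{pv} its reference version, and test with $\eta$. By Lemma~\ref{l:cons}, \eqref{lip} and \eqref{coer},
\begin{equation}\label{e1}
\frac{\mathrm d}{\mathrm dt}\tfrac12\|\eta\|^2\le-c[\eta]^2+CY^{1/2}[\eta]+CY+\|\mathcal R^x\|^2 .
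\end{equation}

Because $\dot{\bar Z}_i$ is bounded,
\[
\frac{\mathrm d}{\mathrm dt}W(Z_i|\bar Z_i)=\big(\mathrm DW(Z_i)-\mathrm DW(\bar Z_i)\big)\cdot(\dot Z_i-\dot{\bar Z}_i)+O(\mathsf r_i^2).
\]
We treat the three components of this product in turn.

The $\rho$-component is at most $C\mathsf r_i(\mathsf r_i+[\eta]_i)$, by \eqref{lip}.

The $y$-component is $W_y(Z_i)\dot\upsilon_i$. By \eqref{py},
\[
W_y(Z_i)\dot\upsilon_i+\frac{\mathrm d}{\mathrm dt}\Big(\tfrac12h^4\dot\upsilon_i^2+h^4\ddot{\bar y}_i\upsilon_i\Big)=h^4\dddot{\bar y}_i\upsilon_i+h^2\mathcal R_i^y\dot\upsilon_i .
\]
The average of the right-hand side over $i$ is at most $CY+\|\mathcal R^y\|^2$.

For the $S$-component put $\varphi_i=\vartheta_i/\Theta_i$. By \eqref{pS}, Lemma~\ref{l:cons} and the boundedness of $\bar{\mathcal F}_i$,
\[
\vartheta_i(\dot S_i-\dot{\bar S}_i)=\varphi_i(\mathcal F_i-\bar{\mathcal F}_i)+O(\vartheta_i^2+h^8).
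\]
The heating part of $\mathcal F_i-\bar{\mathcal F}_i$ is controlled by \eqref{lip}. After summation by parts, the average of the conduction part is
\[
-\frac1N\sum_{i,j}\Big(\bar{\hat\kappa}_i\bar w_{ij}\nabla_{ij}\vartheta+\big(\hat\kappa_iw_{ij}-\bar{\hat\kappa}_i\bar w_{ij}\big)\nabla_{ij}\Theta\Big)\nabla_{ij}\varphi,\qquad
\nabla_{ij}\varphi=\frac{\bar y_j\nabla_{ij}\vartheta-\vartheta_j\nabla_{ij}\bar y}{\Theta_i\Theta_j}.
\]
By \eqref{coer} this is at most $-c[\vartheta]^2+CY^{1/2}[\vartheta]+CY$.

Finally, $\frac{\mathrm d}{\mathrm dt}[\xi]^2\le2[\xi][\eta]$ and $\frac{\mathrm d}{\mathrm dt}\|\xi\|^2\le CY$. Add these estimates to \eqref{e1} and use Young's inequality:
\[
\dot Y\le CY+\|\mathcal R^x\|^2+\|\mathcal R^y\|^2 .
\]
By \eqref{res} and Gronwall's lemma, $Y\le Ch^8$ on $[0,t_*]$.

\emph{Step 3: Conclusion.} The left-hand side of \eqref{boot} is at most
\[
C(NY)^{1/2}\le CN^{1/2}h^4=CN^{-1/10}h^2 .
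\]
So \eqref{boot} holds strictly for large $N$. Under \eqref{boot} the bath amplitudes solve the linear equation \eqref{psi} with bounded coefficients, so the solution cannot cease to exist. Hence $t_*=T$.

The estimate in part 1 follows from \eqref{boot}, \eqref{res} and Lemma~\ref{l:cons}. The empirical densities are then Riemann sums over the lattice $(\ell_i)$, up to $O(h^2)$. For the energy, note that $N$ times the energy of molecule $i$ is
\[
\tfrac12|v_i|^2+\tfrac12h^4\dot y_i^2+e_i+\theta_i-y_i .
\]
Part 2 follows from part 2 of Theorem~\ref{th:cg}.

For part 3, Lemma~\ref{l:SB} and \eqref{mol} give
\[
S_B=\frac1N\sum_i\Big(s(\rho_i,y_i)+\log\frac{\theta_i}{y_i}\Big)+\mathrm{const}+O(\Lambda^{-1})=\int_{\T^3}\rho s\dd x+\mathrm{const}+O(h^2).
\]
Here we used that lattice sums of smooth periodic functions converge faster than any power. The entropy equation in \eqref{NSF} completes the proof.
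\end{proof}

\section{Conclusion and discussion}\label{s:disc}

Every fluid satisfying Assumption~\ref{ass} is a limit of isolated Newtonian systems. Its energy is the Hamiltonian and its entropy is Boltzmann's. Along the way, Theorem~\ref{th:cg} gives GENERIC systems with arbitrarily many evolving temperatures, thermal forces, frictional heating and heat exchange.

\subsection{Relation with models and results in the literature}

For a fixed interaction, hyperbolic scaling is expected to give the Euler equations, with viscosity and conduction appearing only as corrections; see \cite{PS26}. The Euler limit was proved with added noise in \cite{OVY93}, and \cite{Sas14} gives a formal derivation of the corrections. The hard-sphere results of \cite{DHM25} concern a natural interaction, in the dilute regime. Canestrari, Liverani and Olla \cite{CLO23} derived the heat equation for a harmonic chain driven by an external chaotic force. Dolgopyat and Liverani \cite{DL11} obtained a stochastic energy exchange from finitely many weakly coupled geodesic flows. We know of no earlier rigorous derivation of \eqref{NSF} from a Hamiltonian particle system.

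Particle limits with intermediate interaction range go back to Oelschl\"ager \cite{Oel91}. In that line of work, see also \cite{CO24}, viscosity comes from a friction force included in the particle equations. The system \eqref{part} is related to the phenomenological particle models of \cite{Esp97,ER03}, whose particles carry an internal energy.

Several ingredients are borrowed. Baths with displaced rest positions are due to Zwanzig \cite{Zwa73}. Spatially disordered bath couplings appear in \cite{Coh97}, and friction by resonant emission is studied in \cite{BD02}. Density-dependent frequencies are Gr\"uneisen's mechanism for thermal pressure. The rings are finite analogues of the shift group in \cite[App.~C]{MPZ25}. Using a transport variable as a clock is Howland's device \cite{How74}, and \eqref{master} is a coupled power equation of the kind known from waveguides \cite{Mar72}. The corrector in Lemma~\ref{l:cons} follows Strang \cite{Str64}. Lemma~\ref{l:korn} is a discrete, trace-free variant of nonlocal Korn inequalities such as those in \cite{MD14}.

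\subsection{Scope of the result}\label{s:scope}

The potentials depend on $N$, have many-body terms, and contain frozen couplings that distinguish the molecules. The centers and thermometers start from the well-prepared data \eqref{data}. The number of oscillators is far from optimal, and we treat neither fluctuations nor singular fluid solutions.

The baths are harmonic, so they preserve equipartition between frequencies without creating it. Their frequencies are spaced uniformly on a logarithmic scale. Compression therefore changes the density of states only near the ends of the spectrum, and these ends cause the error $1/L$ in Theorem~\ref{th:cg}. Regime (P) avoids this error by leaving the ends cold. We have not obtained exact Gibbs data and polynomial $n$ at the same time.

\appendix
\section{Delayed proofs}

\subsection{Proof of Lemma~\ref{l:prop}}\label{app:prop}

Identify $\be_{\alpha k}$ with the function $\ee^{\ii k\gamma}$ on the $\alpha$-th copy of $\R/2\pi\Z$, equipped with normalized measure. Then
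\[
A_\infty=D-\ii\eps\partial_\gamma+B(t,\gamma),\qquad B(t,\gamma)_{\alpha\alpha'}=b_{\alpha\alpha'}(q(t))\,\Xi_{\alpha\alpha'}(\gamma),
\]
with $\|B\|\lesssim\tau^{-1/2}$ and $\|\partial_\gamma B\|\lesssim\tau^{-3/2}\eps^{-1}\lesssim\eps^{-19}$. Let $\mathcal W_\gamma(t,s)$ be the propagator on $\mathbb C^{NJ}$ of
\[
\dot\psi=\big(-\ii D+\tfrac12\dot G-\ii B(t,\gamma+\eps t)\big)\psi .
\]
The method of characteristics gives
\begin{equation}\label{char}
\big(U(t,s)\be_{\alpha k}\big)(\gamma+\eps t)=\ee^{\ii k(\gamma+\eps s)}\,\mathcal W_\gamma(t,s)\be_\alpha .
\end{equation}
This proves (b). Part (c) follows from Duhamel's formula, since $\tau'\|B\|+\Omega\tau'^2\lesssim\eps^{12}$.

\emph{Part (a).} In this paragraph a bar denotes complex conjugation. By \eqref{Abounds}, the equation for $\mathcal U$ is
\[
\dot\psi=-\ii A\psi+\tfrac12\dot G(\psi+\bar\psi)+\cO(\eps|\psi|).
\]
Let $\mathsf Z=\frac\ii4\dot GD^{-1}$. On a regular path $\|\mathsf Z\|+\|\dot{\mathsf Z}\|\lesssim\Omega^{-1}$, and $\ii(A\mathsf Z+\mathsf ZA)=-\frac12\dot G+\cO(\eps)$. So $\psi+\mathsf Z\bar\psi$ solves $\dot\psi=(-\ii A+\frac12\dot G)\psi$ up to $\cO(\eps|\psi|)$. If $U_K$ denotes the propagator of this last equation, then $\|\mathcal U-U_K\|\lesssim\eps$.

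To compare $U_K$ with $U$, let $d=\eps^{1/2}K$ and $d\le k\le K-d$. Fix $f\in C_c^\infty(-1,1)$ with $f(0)=1$, and let $\mathsf f$ multiply mode $k'$ by $f((k'-k)/d)$. Its range lies in the modes $1,\dots,K$. By Fourier inversion, $\mathsf f$ is a superposition of translations in $\gamma$ by $\varpi/d$, with weights $|\hat f(\varpi)|$. Hence
\[
\|[\mathsf f,A_\infty]\|\le Cd^{-1}\|\partial_\gamma B\|\lesssim\eps^{1/2}.
\]
It follows that $\mathsf fU_K(t,s)\be_{\alpha k}$ solves both the finite and the infinite equation up to $\cO(\eps^{1/2})$, with initial value $\be_{\alpha k}$. It is therefore within $\cO(\eps^{1/2})$ of both $U_K(t,s)\be_{\alpha k}$ and $U(t,s)\be_{\alpha k}$. The remaining values of $k$ form a fraction $\cO(\eps^{1/2})$.

\emph{Part (d).} By \eqref{char}, we must estimate the average over $\gamma$ of the matrix $\big(\E|\mathcal W_\gamma(t,s)_{\alpha'\alpha}|^2\big)$. Its $\ell^1$ operator norm is at most $C$. We may discard the $\gamma$ for which $[\gamma,\gamma+\eps R]$ meets $\pi\Z$, since they have measure $\cO(\eps)$.

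For the other $\gamma$, the characteristic crosses distinct cells, each in time $\tau$. So $\mathcal W_\gamma$ is a product of independent one-cell propagators $\mathsf W$. Flipping, in one cell, all signs attached to one ring conjugates $\mathsf W$ by the reflection of that coordinate. Hence $\E\,\mathsf W_{\alpha\alpha'}\overline{\mathsf W_{\alpha\alpha''}}=0$ for $\alpha'\ne\alpha''$. The matrix of second moments of the product is thus the product of the matrices $\mathsf P=(\E|\mathsf W_{\alpha'\alpha}|^2)$.

Consider a full cell, crossed during $[t_0,t_0+\tau]$. We have $\tau\|B\|\lesssim\tau^{1/2}$. So $\mathsf W\be_\alpha$ equals the first two terms of its Dyson series in $B$, up to $\cO(\tau)$ in $\ell^2$. The zeroth term is a multiple of $\be_\alpha$. The first-order term has at most $4N$ nonzero components $\alpha'$. For each of them, during the crossing,
\begin{itemize}
\item $|D_{\alpha'}-D_\alpha|\lesssim\Delta\Omega$, so the relative phase changes by $\cO(\tau\Delta\Omega)=\cO(\eps^2)$;
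\item $b_{\alpha'\alpha}$ changes by $\cO(\tau/\Delta)=\cO(\eps^2)$;
\item $\int\Xi_{\alpha'\alpha}(\gamma+\eps t)\dd t=\pm\tau^{1/2}$.
\end{itemize}
This component therefore has modulus $\tau^{1/2}(|b_{\alpha'\alpha}(t_0)|+\cO(\eps^2))$. By the Cauchy--Schwarz inequality,
\[
\sum_{\alpha'\ne\alpha}\big|\,|\mathsf W_{\alpha'\alpha}|^2-\tau b_{\alpha'\alpha}(t_0)^2\big|\lesssim\eps^2\tau+\tau^{3/2}.
\]
Also, $\frac{\mathrm d}{\mathrm dt}|\psi|^2=\langle\psi,\dot G\psi\rangle$ gives $|\mathsf W\be_\alpha|^2=1+\tau\dot G_i(t_0)+\cO(\tau^{3/2})$. This determines the diagonal entry. In the $\ell^1$ operator norm we obtain
\[
\mathsf P=I+\tau\mathcal L(t_0)+\cO(\eps^2\tau)=P(t_0+\tau,t_0)+\cO(\eps^2\tau).
\]
For the two incomplete cells, both matrices equal $I+\cO(\tau)$. All partial products are bounded by $C$, so telescoping over at most $R/\tau+2$ cells proves (d).\qed

\subsection{Proof of Lemma~\ref{l:korn}}\label{app:korn}

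We first show that for $k\in\R^3$, $\mathsf a\in\mathbb C^3$ and $\nu\in\mathbb C$,
\begin{equation}\label{symb}
\int_{|z|\le1/4}\big|(z\cdot\mathsf a)(1-\ee^{-\ii k\cdot z})-\nu|z|^2\big|^2\dd z\ge c\big(\min(1,|k|^2)|\mathsf a|^2+|\nu|^2\big).
\end{equation}
This is clear for $k=0$. If it fails, there is a sequence with $\min(1,|k|^2)|\mathsf a|^2+|\nu|^2=1$ along which the integral tends to zero.

Suppose first that $k$ stays bounded. In the limit, $(z\cdot\mathsf a)\,l(z)=\nu|z|^2$ on the ball, with $(\mathsf a,\nu)\ne0$. Here $l(z)=1-\ee^{-\ii k\cdot z}$ or, after rescaling $\mathsf a$, $l(z)=\ii k\cdot z$, for some $k\ne0$. Restricting to the plane $k\cdot z=0$ gives $\nu=0$, and then $\mathsf a=0$, a contradiction.

If $|k|\to\infty$, the Riemann--Lebesgue lemma shows that the integral tends to $\int(|z\cdot\mathsf a-\nu|z|^2|^2+|z\cdot\mathsf a|^2)\dd z>0$. This proves \eqref{symb}.

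Write $\nabla_z\eta(x)=(\eta(x)-\eta(x-hz))/h$. By Plancherel's theorem and \eqref{symb}, for any fixed $C_0$ and all $\eta,\nu\in L^2(\T^3)$,
\[
\iint_{|z|\le C_0}|\nabla_z\eta|^2\dd z\dd x+\int\nu^2\dd x\le C\iint_{|z|\le1/4}\big(z\cdot\nabla_z\eta-\nu|z|^2\big)^2\dd z\dd x .
\]
Apply this to the functions equal to $\eta_i$ and $\nu_i$ on the sets $X^h(t,\ell_i+[0,N^{-1/3})^3)$. These sets partition the torus. Their volumes are comparable to $1/N$, and their diameters are $O(N^{-1/3})=o(h)$.

For large $C_0$, the left-hand side dominates $c([\eta]^2+\|\nu\|^2)$. On the right, if $x$ lies in set $i$ and $x-hz$ in set $j$, then $z=\bar z_{ij}+o(1)$. In particular $|\bar z_{ij}|\le\frac12$, so $\bar w_{ij}\ge c/(Nh^3)$. Replacing $z$ by $\bar z_{ij}$ costs $o(1)([\eta]^2+\|\nu\|^2)$, which is absorbed on the left.\qed

\begin{thebibliography}{99}\small
\bibitem{BD02} L.~Bruneau, S.~De Bi\`evre. A Hamiltonian model for linear friction in a homogeneous medium. \emph{Comm. Math. Phys.} 229 (2002), 511--542.
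\bibitem{CLO23} G.~Canestrari, C.~Liverani, S.~Olla. Heat equation from a deterministic dynamics. arXiv:2310.13338.
\bibitem{Coh97} D.~Cohen. Unified model for the study of diffusion localization and dissipation. \emph{Phys. Rev. E} 55 (1997), 1422.
\bibitem{CO24} J.~Correa, C.~Olivera. From particle systems to the stochastic compressible Navier--Stokes equations of a barotropic fluid. arXiv:2401.17995.
\bibitem{DHM25} Y.~Deng, Z.~Hani, X.~Ma. Hilbert's sixth problem: derivation of fluid equations via Boltzmann's kinetic theory. arXiv:2503.01800.
\bibitem{DL11} D.~Dolgopyat, C.~Liverani. Energy transfer in a fast-slow Hamiltonian system. \emph{Comm. Math. Phys.} 308 (2011), 201--225.
\bibitem{Esp97} P.~Espa\~nol. Dissipative particle dynamics with energy conservation. \emph{Europhys. Lett.} 40 (1997), 631--636.
\bibitem{ER03} P.~Espa\~nol, M.~Revenga. Smoothed dissipative particle dynamics. \emph{Phys. Rev. E} 67 (2003), 026705.
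\bibitem{GO97} M.~Grmela, H.~C.~\"Ottinger. Dynamics and thermodynamics of complex fluids. I. \emph{Phys. Rev. E} 56 (1997), 6620--6632.
\bibitem{How74} J.~S.~Howland. Stationary scattering theory for time-dependent Hamiltonians. \emph{Math. Ann.} 207 (1974), 315--335.
\bibitem{Mar72} D.~Marcuse. Derivation of coupled power equations. \emph{Bell Syst. Tech. J.} 51 (1972), 229--237.
\bibitem{MD14} T.~Mengesha, Q.~Du. Nonlocal constrained value problems for a linear peridynamic Navier equation. \emph{J. Elasticity} 116 (2014), 27--51.
\bibitem{MPZ25} A.~Mielke, M.~A.~Peletier, J.~Zimmer. Deriving a GENERIC system from a Hamiltonian system. arXiv:2404.09284.
\bibitem{Mos65} J.~Moser. On the volume elements on a manifold. \emph{Trans. Amer. Math. Soc.} 120 (1965), 286--294.
\bibitem{Oel91} K.~Oelschl\"ager. On the connection between Hamiltonian many-particle systems and the hydrodynamical equations. \emph{Arch. Rational Mech. Anal.} 115 (1991), 297--310.
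\bibitem{OVY93} S.~Olla, S.~R.~S.~Varadhan, H.-T.~Yau. Hydrodynamical limit for a Hamiltonian system with weak noise. \emph{Comm. Math. Phys.} 155 (1993), 523--560.
\bibitem{Ott05} H.~C.~\"Ottinger. \emph{Beyond Equilibrium Thermodynamics}. Wiley, 2005.
\bibitem{PS25} M.~A.~Peletier, M.~Seri. A geometric formulation of GENERIC stochastic differential equations. arXiv:2509.09566.
\bibitem{PS26} M.~Pulvirenti, S.~Simonella. Some considerations on the fluid-dynamical limit of particle systems. arXiv:2609.18550.
\bibitem{Sas14} S.~Sasa. Derivation of hydrodynamics from the Hamiltonian description of particle systems. \emph{Phys. Rev. Lett.} 112 (2014), 100602.
\bibitem{Str64} G.~Strang. Accurate partial difference methods II. Non-linear problems. \emph{Numer. Math.} 6 (1964), 37--46.
\bibitem{Ver18} R.~Vershynin. \emph{High-Dimensional Probability}. Cambridge University Press, 2018.
\bibitem{Zwa73} R.~Zwanzig. Nonlinear generalized Langevin equations. \emph{J. Stat. Phys.} 9 (1973), 215--220.
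\end{thebibliography}
\end{document}
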